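\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[centering,vscale=0.72,hscale=0.7]{geometry}
\usepackage{url}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\kk}{\mathbf k}
\newcommand{\zz}{\mathbf z}
\newcommand{\e}{\varepsilon}
\newcommand{\sq}{\mathsf q}
\newcommand{\sN}{\mathsf N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\HB}{\operatorname{H}}
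\newcommand{\PH}{\operatorname{PH}}
\newcommand{\B}{\operatorname{B}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\wind}{\operatorname{wind}}

\title{On the linearity of genus one handlebody groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the mapping class group of a solid torus with any number of marked points on its
boundary is linear. Equivalently, a subgroup of a genus one mapping class group is linear as soon as
none of its elements acts hyperbolically on the homology of the torus.
The faithful representation is the monodromy of a local system over the configuration space of the
Tate curve. It comes from four extra points moving on a $\Gamma$-covering of the curve, where $\Gamma=\Z/3\Z$.
We show that an elliptic unit on this covering can replace the characters of the torus that are not invariant
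under the Dehn twist. We also show that the pairing between forks and noodles still detects intersections when one of its two
parameters is replaced by suitable non-commuting matrices.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

This paper is about finite dimensional monodromy representations in genus one.
In genus zero, the hypergeometric local systems attached to the Knizhnik--Zamolodchikov equation
include one, due to Lawrence \cite{Law}, that Bigelow \cite{Big} and Krammer \cite{Kra} proved to be faithful.
Whether the mapping class groups $\Mod_{g,n}$ of surfaces of genus $g$ with $n$ marked points are all linear
is an old question of Birman (see \cite[\S1]{Mar}). Positive answers are available:
\begin{itemize}
\item in genus zero, and for the closed surface of genus two \cite{BB,Kor};
\item in genus one when $n\leq3$, through a relation with Artin groups of spherical type \cite{Sor}.
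\end{itemize}
We refer to \cite[\S3.8]{GJ} for the parallel question about surface braid groups.

Calaque and Gonzalez \cite{CG} introduced the ellipsitomic Knizhnik--Zamolodchikov--Bernard (KZB) connection,
which lives on $\Gamma$-twisted configuration spaces of elliptic curves.
Our aim is to use these spaces to construct a faithful finite rank local system on the configuration space of
any number of points on the Tate curve. The fundamental group of this space is the pure handlebody group of genus one.

\medskip

In what follows $\e,h,s,t$ are indeterminates, $\kk:=\C((\e))(h,s,t)$, and $\Gamma:=\Z/3\Z$.
A group is called \textit{linear} if it embeds in $\GL_d(\C)$ for some $d$.

\medskip

\noindent\textbf{The planar case.}
Let two points move in a punctured disc. Consider the rank one local system with monodromy $\sq$ when one of
them circles a puncture, and $t$ when they are exchanged. The braid group acts on the twisted homology.
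Bigelow proves that the pairing between two kinds of cycles, forks and noodles, detects whether two
arcs intersect. Krammer proves that at $t=0$ the matrices of positive braids have non-negative entries for $0<\sq<1$.
Both arguments use that all punctures have the same monodromy $\sq$, and that $t$ is a free parameter.

\medskip

\noindent\textbf{The obstruction in genus one.}
On the torus, the loop in which one point circles another is a commutator. For the universal elliptic KZB connection
\cite{CEE} this is the relation $[x_i,y_j]=t_{ij}$. It rules out free scalar parameters $\sq$ and $t$ (see \cite{AK,BGG}).
An--Ko \cite{AK} and Blanchet--Palmer--Shaukat \cite{BPS} keep generic parameters by working over
group rings of Heisenberg type, but the modules are then infinite dimensional over the ground field.

\medskip

\noindent\textbf{The twisted setting.}
In \cite{CG} the relation becomes $[x_i,y_j]=\sum_{\alpha\in\Gamma}t_{ij}^\alpha$.
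Scalar residues are thus allowed on a twisted configuration space, provided that they add up to zero over $\Gamma$.
The corresponding local systems are powers of elliptic units.

\medskip

\noindent\textbf{Handlebody groups.}
View the torus as the boundary of a solid torus, and let $A$ be the homology class of a meridian.
The \textit{handlebody group} $\HB_{1,n}\subset\Mod_{1,n}$ consists of the classes that extend to the solid torus,
that is, of those that send $A$ to $\pm A$. It contains the kernel of $\Mod_{1,n}\to\SL_2(\Z)$,
and the stabilizer of every meridian.

\begin{maintheorem}
The group $\HB_{1,n}$ is linear for every $n$.
\end{maintheorem}

To our knowledge this is new for all $n\geq4$. The proof has three ingredients.
\begin{enumerate}
\item The parameter $\sq$ is replaced by the commutator of two $3\times3$ matrices that are congruent to $1$ modulo $\e$.
All conjugates of this commutator have the same leading term, and this is enough to retain Krammer's positivity.
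Non-abelian coefficients in homological representations go back to Long and Moody \cite{Lon}.
\item The parameter $t$ is carried by an elliptic unit. We sort the intersection points of two arcs
according to their position in the universal cover, and show that the extreme ones do not feel the unwanted poles of that unit.
\item On a fixed torus, a generic character of the homology would single out the extreme points. The meridian twist only preserves
characters that are trivial on $A$, and this is the main difficulty. We overcome it by using \textit{two} pairs of points, coupled
by a second unit. On the points that are extreme in one direction, this unit behaves exactly like the missing character in the other direction.
\end{enumerate}

We do not prove that the whole group $\Mod_{1,n}$ is linear. Remark \ref{rem:full} says where the method stops.

\medskip

\noindent\textbf{Plan of the paper.}
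\begin{itemize}
\item In Section \ref{sec:construction} we construct the representation.
\item In Section \ref{sec:planar}, which is about the disc, we extend Bigelow's key lemma to matrix coefficients.
\item In Section \ref{sec:faithful} we prove faithfulness and derive some consequences.
\item An appendix fixes our conventions on local systems and twisted intersections.
\end{itemize}


\section{Local systems on configuration spaces of the Tate curve}\label{sec:construction}

\subsection{The handlebody group as a fundamental group}

For $0<|q|<1$ we set $E_q:=\C^\times/q^\Z$, and we let $A$ be the class of the unit circle. Define
\[
\cT_n:=\{(q,\zz)\ |\ 0<|q|<1,\ \zz=(z_1,\dots,z_n)\in E_q^n,\ z_1=1,\ z_i\neq z_j\textrm{ if }i\neq j\}\,.
\]
This is the pull-back of $\mathcal M_{1,n}\to\mathcal M_{1,1}$ along the covering of $\mathcal M_{1,1}$ by the punctured $q$-disc.
Hence $\PH_{1,n}:=\pi_1(\cT_n)$ is the group of mapping classes that fix $A$ and every marked point.
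It has finite index in $\HB_{1,n}$. It is an iterated extension of finitely generated free groups, so it is finitely generated and torsion-free.

We write $\cK$ for the rank one local system on the Tate curve $\bigcup_qE_q$ associated with the $\Z$-covering
$\C^\times\to E_q$ and the character $q^k\mapsto h^k$.

\subsection{A rank three local system}

The space $\cT_2$ is the Tate curve minus its origin. It has the homotopy type of the mapping torus of a Dehn twist, so that
\[
\pi_1(\cT_2)=\langle A,B,T\ |\ TAT^{-1}=A,\ TBT^{-1}=BA\rangle\,.
\]
Here $A,B$ generate the fundamental group of a fiber, and a small counterclockwise loop around the origin is
conjugate in the fiber to $(ABA^{-1}B^{-1})^{\pm1}$.

\begin{lemma}\label{lem:V}
There is a representation $\pi_1(\cT_2)\to\GL_3(\C[[\e]])$ in which $A\equiv B\equiv1$ modulo $\e$, and
\[
ABA^{-1}B^{-1}=1+\e^2\operatorname{diag}(1,-2,1)+O(\e^3)\,.
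\]
\end{lemma}
\begin{proof}
Let $E_{ij}$ be the matrix units, $b:=E_{21}+E_{32}$, and $\ell:=e_3^*-\frac{\e^2}2e_1^*$. We set
\[
B:=\exp(\e b)\,,\qquad T:=1+e_1\otimes\ell\,,\qquad T':=B^{-1}TB\,,\qquad A:=T'T^{-1}\,.
\]
The second relation holds by definition. Since $B^{\pm1}e_1=e_1\pm\e e_2+\frac{\e^2}2e_3$ is killed by $\ell$, both
products of $T-1$ and $T'-1$ vanish. Thus $T$ commutes with $T'$, and hence with $A$.
Finally $A=1+\e a+O(\e^2)$ with $a=E_{12}-E_{23}$, and $[a,b]=\operatorname{diag}(1,-2,1)$.
\end{proof}

We denote the corresponding local system on $\cT_2$ by $\cV$.

\subsection{Two units on the $\Gamma$-covering}\label{sec:units}

Consider the $\Gamma$-covering $\tilde E_q:=\C^\times/q^{3\Z}\to E_q$. The function
\[
\vartheta(x):=(1-x)\prod_{k\geq1}(1-q^{3k}x)(1-q^{3k}x^{-1})
\]
satisfies $\vartheta(q^3x)=-x^{-1}\vartheta(x)$. Therefore
\[
f(x):=\frac{\vartheta(x)^2}{\vartheta(qx)\,\vartheta(q^{-1}x)}\qquad\textrm{and}\qquad
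g(x):=\frac{\vartheta(q^{-1}x)^3}{x^2\,\vartheta(qx)^3}
\]
are meromorphic functions on $\tilde E_q$, with divisors $2(1)-(q)-(q^{-1})$ and $3(q)-3(q^{-1})$.
For fixed $q$, write $\sim$ for equality up to a non-zero constant and a convergent product of factors $(1-q^kx^{\pm1})^{\pm1}$ with $k>0$.
Then $\vartheta(x)\sim1-x$, $\vartheta(qx)\sim1$ and $\vartheta(q^{-1}x)\sim x$, so that
\begin{equation}\label{eq:fg}
f(x)\sim\frac{(1-x)^2}{x}\,,\qquad g(x)\sim x\,.
\end{equation}

\subsection{The representation}

Given $(q,\zz)\in\cT_n$, let $X\subset\tilde E_q^4$ be the set of $(w_1,\dots,w_4)$ such that:
\begin{itemize}
\item no $w_a$ lies over a marked point;
\item $w_1/w_2$ and $w_3/w_4$ are different from $1,q,q^{-1}$;
\item $w_1/w_3$ and $w_2/w_4$ are different from $q,q^{-1}$.
\end{itemize}
Let $O\subset E_q$ be a small closed disc centered at $z_2$, and let $X'\subset X$ be the locus where some $w_a$ lies over $O$.
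These conditions involve only the marked points, the disc, and the deck transformations of $\tilde E_q\to E_q$.
Hence the pairs $(X,X')$ form a locally trivial bundle over $\cT_n$. A mapping class acts on the fiber
diagonally, through its lift to $\tilde E_q$.

On the total space of this bundle we define, with the notation of \S\ref{app:ls},
\[
\cL:=t^{[f(w_1/w_2)f(w_3/w_4)]}\otimes s^{[g(w_1/w_3)g(w_2/w_4)]}\otimes
\bigotimes_{a=1}^4\Big(\cK(w_a)\otimes\bigotimes_{k=1}^n\cV(w_a/z_k)\Big)\,.
\]
Here $\cK(w_a)$ and $\cV(w_a/z_k)$ are pull-backs along the indicated maps to $E_q$.
The system $\cL$ is defined over $\C[[\e]][h^{\pm1},s^{\pm1},t^{\pm1}]$, and we extend scalars to $\kk$.
The pair $(X,X')$ has the homotopy type of a finite CW-pair, so
\[
\mathbb H:=H^4(X,X';\cL)
\]
has finite dimension over $\kk$. It does not change when $O$ is shrunk. These spaces form a local system on $\cT_n$, whose monodromy we denote by
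\[
\mu_n:\PH_{1,n}\longrightarrow\GL(\mathbb H)\,.
\]


\section{Forks and noodles with matrix coefficients}\label{sec:planar}

In this section $D\subset\C$ is a closed topological disc, and $Q$ is a set of $m\geq2$ interior points.

\subsection{Uniform local systems}

A \textit{lasso} is a loop that follows a path, circles one point of $Q$ once, and returns along the same path.

\begin{definition}
Let $\cU$ be a local system of free $\C[[\e]]$-modules of finite rank on $D-Q$, whose reduction modulo $\e$ is constant with fiber $U$.
We say that $\cU$ is \textit{uniform} if there are $0\neq v\in U$ and $\kappa\in\C^\times$ such that the monodromy $c$ along any counterclockwise lasso satisfies
\[
1-c=\e^2Z_c\,,\qquad Z_cv\equiv\kappa v\mod\e\,.
\]
A vector of $\cU_a\otimes\cU_b$ is then called \textit{positive} if it equals $\e^{2r}y$, where $r\geq0$ and
$y\equiv\nu\kappa^r\,v\otimes v$ modulo $\e$ for some real $\nu>0$.
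\end{definition}

Positive vectors are non-zero. They are stable under sums, under parallel transport in either factor, and under $(1-c)\otimes1$ and $1\otimes(1-c)$.

\begin{example}\label{ex:uniform}
(i) The \textit{scalar system}, of rank one with $c=1-\e^2$, is uniform.

(ii) Let $D$ be a disc in the universal cover of $E_q$, and let $Q$ be the set of lifts of marked points in $D$.
The pull-back of $\bigotimes_k\cV(w/z_k)$ is uniform, with $v=e_1^{\otimes n}$. Indeed, a lasso around a lift of $z_k$ acts only on
the $k$-th factor. It acts there by a conjugate of $(ABA^{-1}B^{-1})^{\pm1}$, where the sign is fixed and the conjugating matrix is congruent to $1$ modulo $\e$.
\end{example}

\subsection{The pairing}

An \textit{angle function} on a set of pairs $(a,b)$ of distinct points is a continuous real function $\theta$ with $b-a\in\R e^{\mathrm i\pi\theta(a,b)}$.

Let $F\subset D-Q$ be an oriented open simple arc, in the interior of $D$, that joins two distinct points of $Q$.
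We decorate $F$ with a flat section $\tilde v$ of $\cU$ that reduces to $v$, and with a symmetric angle function $\theta_F$ on pairs of distinct points of $F$.
Let $L,L'$ be disjoint paths in $D-Q$, transverse to $F$, and let $\theta$ be an angle function on $L\times L'$. We set
\[
\langle L,L'\rangle_F:=\sum_{a\in L\cap F}\ \sum_{b\in L'\cap F}\epsilon_a\epsilon_b\;t^{\theta_F(a,b)-\theta(a,b)}\;\tilde v(a)\otimes\tilde v(b)\,,
\]
where $\epsilon_a,\epsilon_b$ are the intersection signs, and the fibers of $\cU$ along each path are identified by parallel transport.

This is the twisted intersection (\S\ref{app:int}) of $L\times L'$ with the two components of $F\times F$ minus the diagonal,
for the local system $(\cU\boxtimes\cU)\otimes t^{[(b-a)^2]}$. When $L$ and $L'$ have their ends on $\partial D$,
it is therefore invariant, up to parallel transport, under isotopies of $F$ and under homotopies that keep $L,L'$ disjoint and their ends on $\partial D$.
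An orientation preserving homeomorphism carries along all the data, including $\cU$ and the angle functions, and preserves the pairing.
If it fixes $\partial D$, it does not change the values of $\theta$ at pairs of boundary points.

We will use the Key Lemma of \cite[\S3]{Big} in the following form.

\begin{lemma}[Bigelow]\label{lem:Big}
Let $L$ be a simple arc with ends on $\partial D$, and $L'$ a parallel copy. If $F$ cannot be isotoped off $L$,
then $\langle L,L'\rangle_F\neq0$ for the scalar system.
\end{lemma}

In \cite{Big} it is $F$, and not $L$, that is replaced by two parallel copies. This makes no difference.
Starting from either pairing and doubling the remaining arc splits each intersection point in two, which multiplies the pairing by a
non-zero binomial in $t$. The two results agree up to a unit and a substitution $t\mapsto\pm t^{\pm1}$.
Note also that $1-\e^2$ is transcendental over $\C$.

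\subsection{Krammer's matrices}

Take $D=[0,m+1]\times[-1,1]$ and $Q=\{1,\dots,m\}$. Let $I_k$ be the segment $(k,k+1)$, and $\sigma_k\in\B_m$ the counterclockwise half twist along $I_k$.
Write $\B_m^+$ for the monoid generated by the $\sigma_k$, and $\Delta$ for the half twist of all the points.

Krammer's representation $\rho$ acts on the free $\Z[\sq^{\pm1},t^{\pm1}]$-module with basis $x_{ij}$, $1\leq i<j\leq m$.
By \cite[\S3]{Kra}, the coordinates of $y'=\sigma_ky$ are
\begin{equation}\label{eq:Kra}
\begin{aligned}
y'_{ik}&=y_{i,k+1}+(1-\sq)y_{ik}\,,& y'_{i,k+1}&=\sq\,y_{ik}&&(i<k),\\
y'_{k+1,j}&=\sq\,y_{kj}+(1-\sq)y_{k+1,j}\,,& y'_{kj}&=y_{k+1,j}&&(j>k+1),\\
y'_{k,k+1}&=t\big(\sq^2y_{k,k+1}+\ell_k(y)\big)\,,& y'_{ij}&=y_{ij}&&(i,j\neq k,k+1).
\end{aligned}
\end{equation}
Here $\ell_k$ is a linear form in the coordinates other than $y_{k,k+1}$. Its coefficient on $y_{ij}$ lies in $\Z[\sq]$ and depends only on $i-k$ and $j-k$.
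For $\gamma\in\B_m^+$, let $\rho_0(\gamma)$ be the value of $\rho(\gamma)$ at $t=0$. The non-zero entries of $\rho_0(\sigma_k)$ are $1$, $\sq$ and $1-\sq$,
so no cancellation occurs in products of such matrices. We need two facts from \cite{Kra}, namely Lemma 3.2 and Theorem 6.1(b):
\begin{itemize}
\item[(K1)] $\Delta x_{ij}$ is $t\,x_{m+1-j,m+1-i}$ times a power of $\sq$;
\item[(K2)] if $\gamma\in\B_m^+-\Delta\B_m^+$, then $\rho_0(\gamma)\neq0$.
\end{itemize}

\begin{lemma}\label{lem:arc}
Every arc $F$ is isotopic to $\gamma I_k$ for some $k$ and some $\gamma\in\B_m^+$ with $\rho_0(\gamma)x_{k,k+1}\neq0$.
\end{lemma}
\begin{proof}
Write $F=\beta I_1$, ignoring orientations, and let $r>0$. By \eqref{eq:Kra}, $\sigma_1^{-r}x_{12}=(t\sq^2)^{-r}x_{12}$.
For any other basis vector $x$, the vector $\sigma_1^{-r}x$ is the sum of a vector independent of $t$ and a multiple of $x_{12}$
in which all exponents of $t$ exceed $-r$. So for large $r$, the least exponent of $t$ in $\rho(\beta\sigma_1^{-r})$ occurs in the column $x_{12}$.

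Write $\beta\sigma_1^{-r}=\gamma\Delta^d$ with $\gamma\in\B_m^+-\Delta\B_m^+$. By (K1) and (K2), that least exponent is $d$.
We have $\Delta^dI_1=I_k$ with $k\in\{1,m-1\}$, and $\Delta^dx_{12}$ is $t^dx_{k,k+1}$ times a power of $\sq$. The claim follows, since $\sigma_1I_1=I_1$.
\end{proof}

\subsection{Positivity}

Let $U_i$ be the thin counterclockwise lasso that descends vertically from the top edge of $D$ to $i$.
Let $V_j$ be the thin clockwise lasso that rises vertically from the bottom edge to $j$.
For $0\leq k\leq m$, let $L_k$ be the vertical arc with abscissa $k+\frac12$, oriented upwards, and let $L_k'$ be a copy slightly to its right.
When two paths are separated by a vertical line, we use the angle function with values in $(-\frac12,\frac12)$. We set
\[
\phi_{ij}(F):=\langle U_i,V_j\rangle_F\quad(i<j)\,,\qquad\psi_{kl}(F):=\langle L_k,L'_l\rangle_F\quad(k\leq l)\,.
\]
Stretch $U_i$ down to the bottom edge, so that it becomes $L_i-L_{i-1}$. Stretch $V_j$ up to the top edge, so that it becomes $L'_{j-1}-L'_j$.
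Identify fibers along the bottom edge in the first tensor factor, and along the top edge in the second. Then
$\phi_{ij}=\psi_{i,j-1}-\psi_{i-1,j-1}-\psi_{ij}+\psi_{i-1,j}$. Since $\psi_{0l}=\psi_{km}=0$, we get
\begin{equation}\label{eq:psi}
\psi_{kl}=\sum_{i\leq k,\ j>l}\phi_{ij}\,.
\end{equation}

\begin{lemma}\label{lem:rec}
Assume that all exponents of $t$ in the $\phi_{ij}(F)$ are at least $d$. Then the same holds for the $\phi_{ij}(\sigma_kF)$.
Let $y_{ij}$ and $y'_{ij}$ be the respective coefficients of $t^d$. Up to parallel transport in each term,
\begin{align*}
y'_{ik}&=y_{i,k+1}+\big(1\otimes(1-c)\big)y_{ik}\,,& y'_{i,k+1}&=y_{ik}&&(i<k),\\
y'_{k+1,j}&=y_{kj}+\big((1-c)\otimes1\big)y_{k+1,j}\,,& y'_{kj}&=y_{k+1,j}&&(j>k+1),\\
y'_{k,k+1}&=0\,,& y'_{ij}&=y_{ij}&&(i,j\neq k,k+1),
\end{align*}
where each $c$ is the monodromy along a counterclockwise lasso.
\end{lemma}
\begin{proof}
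We have $\phi_{ij}(\sigma_kF)=\langle\sigma_k^{-1}U_i,\sigma_k^{-1}V_j\rangle_F$. Under $\sigma_k^{-1}$ the point $k$ passes above the point $k+1$.
After sliding endpoints along the edges, we find
\[
\sigma_k^{-1}U_k\simeq U_{k+1}\,,\qquad\sigma_k^{-1}U_{k+1}\simeq U_{k+1}^{-1}U_kU_{k+1}\,.
\]
For $j>k+1$ these homotopies take place to the left of $V_j$, so they respect the angle functions.
For a path $\alpha$, let $\Sigma(\alpha)$ be $\langle\alpha,V_j\rangle_F$ read in the fiber at the start of $\alpha$,
and let $c_\alpha$ be the transport along $\alpha$. Then $\Sigma(\alpha\alpha')=\Sigma(\alpha)+c_\alpha^{-1}\Sigma(\alpha')$.
For $\alpha=U_{k+1}$ and $\alpha'=U_k$ this gives
\[
\Sigma(\alpha^{-1}\alpha'\alpha)=c_\alpha\big(\Sigma(\alpha')+c_{\alpha'}^{-1}(1-c_{\alpha'})\Sigma(\alpha)\big)\,.
\]
This proves the second line. The first line follows by rotating the picture through $\pi$. The rotation turns the $U$'s into the $V$'s
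with the opposite orientation, which changes all three terms by the same sign. Lassos around the other points are not moved.

It remains to treat $(i,j)=(k,k+1)$. The pair $(\sigma_k^{-1}U_k,\sigma_k^{-1}V_{k+1})$ is homotopic to $(U_{k+1},V_k)$.
During the homotopy the upper endpoints slide to the right and the lower ones to the left, so the angle function at the endpoints decreases past $-\frac12$.
It ends up one less than the standard angle function. Hence
\[
\phi_{k,k+1}(\sigma_kF)=t\,\langle U_{k+1},V_k\rangle_F\,.
\]
Stretching the lassos expresses $\langle U_{k+1},V_k\rangle_F$ through the $\langle L'_l,L_i\rangle_F$ with $i\leq k\leq l$.
These are the $\psi_{il}$ with their tensor factors exchanged, because $\theta_F$ is symmetric. By \eqref{eq:psi}, their exponents are at least $d$.
\end{proof}

\begin{proposition}\label{prop:pos}
There are an integer $d(F)$ and a non-empty set $S(F)$ of pairs $i<j$, independent of $\cU$ and $\tilde v$, with the following properties.
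All exponents of $t$ in the $\phi_{ij}(F)$ are at least $d(F)$. The coefficient of $t^{d(F)}$ in $\phi_{ij}(F)$ is positive if $(i,j)\in S(F)$, and zero otherwise.
\end{proposition}
\begin{proof}
Write $F=\gamma I_k$ as in Lemma \ref{lem:arc}, and pull back all the data by $\gamma$. The angle function on $I_k$ is an integer constant $d$.
Only $\psi_{kk}(I_k)$ is non-zero. So $\phi_{k,k+1}(I_k)$ is $t^d$ times a positive vector, and the other $\phi_{ij}(I_k)$ vanish.

Now apply Lemma \ref{lem:rec} once for each letter of $\gamma$. At every step the coefficients of $t^d$ are zero or positive.
Comparing with \eqref{eq:Kra}, we see that the set of non-zero ones evolves as it does under $\rho_0$.
So we may take $d(F)=d$, and for $S(F)$ the support of $\rho_0(\gamma)x_{k,k+1}$.
\end{proof}

\subsection{Detecting intersections}

\begin{theorem}\label{thm:planar}
Lemma \ref{lem:Big} holds for every uniform local system.
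\end{theorem}
\begin{proof}
We may assume that $(L,L')=(L_k,L'_k)$. Let $\delta\in\B_m^+$ be the product of the half twists of $\{1,\dots,k\}$ and of $\{k+1,\dots,m\}$,
and set $F_r:=\delta^rF$. As $\delta$ fixes $L_k$ and $L'_k$, we have $\psi_{kk}(F_r)=\psi_{kk}(F)$.

The sequence $d(F_r)$ is non-decreasing by Lemma \ref{lem:rec}. It can be computed with the scalar system, for which $\psi_{kk}(F)\neq0$.
By \eqref{eq:psi} it is therefore bounded above. Choose $r$ with $d(F_{r+1})=d(F_r)$.

By (K1), applied to each of the two blocks, $\rho_0(\delta)$ kills $x_{ij}$ whenever $j\leq k$ or $i>k$.
If $S(F_r)$ contained only such pairs, Lemma \ref{lem:rec} would give $d(F_{r+1})>d(F_r)$. So $S(F_r)$ contains a pair with $i\leq k<j$.
By \eqref{eq:psi} and Proposition \ref{prop:pos}, for any uniform system the coefficient of $t^{d(F_r)}$ in $\psi_{kk}(F_r)$ is a non-empty sum of positive vectors.
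It is thus non-zero.
\end{proof}


\section{Faithfulness of the monodromy}\label{sec:faithful}

We fix $n\geq3$, and a base point $(q,\zz)$ for which the $|z_k|$ are distinct modulo $|q|^\Z$. We drop the subscript $q$.
Write $q=e^{2\pi\mathrm i\tau}$ and $\Lambda=\Z+\tau\Z$. The map $\zeta\mapsto e^{2\pi\mathrm i\zeta}$ gives a tower of coverings
\[
\C\longrightarrow\C^\times\longrightarrow\tilde E\longrightarrow E=\C/\Lambda\,.
\]

\subsection{Forks and noodles on the torus}

A \textit{$z_k$-meridian} is a simple closed curve in $E$, homologous to $\pm A$, that passes through $z_k$ and through no other marked point.

Let $F$ be a $z_1$-meridian disjoint from $O$. Removing $z_1$, we view it as an open arc. If $\tilde F\subset\tilde E$ is one of its three lifts,
then $X\cap\tilde F^4$ is defined in $\tilde F^4$ by $w_1\neq w_2$ and $w_3\neq w_4$. It has four components. Each is an open cell, closed in $X$ and disjoint from $X'$.
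We call these components the \textit{forks over $F$}.

Let $N$ be the $z_2$-meridian $|w|=|z_2|$. Take a thin band $r'\leq|w|\leq|z_2|$ and remove from it the interior of $O$.
What remains is a long rectangle $\sN$, with long sides $N_1\subset N$ and $N_2$. Given a lift of $\sN$ to $\tilde E$, the products
\[
\tilde N_i\times\tilde N_j\times\tilde N_k\times\tilde N_l\,,\qquad\{i,j\}=\{k,l\}=\{1,2\}\,,
\]
are cubes in $X$ with boundary in $X'$. We call them \textit{noodles}. The band is always taken so thin that $F$ crosses it
in one short segment near each point of $F\cap N$.

\begin{proposition}\label{prop:key}
If $F$ and $N$ are in minimal position and intersect, then there are a fork $\Phi$ over $F$ and a noodle $\Psi$ whose twisted intersection $I(\Psi,\Phi)$ is non-zero.
\end{proposition}

The proof takes up the next two subsections.

\subsection{Winding numbers}

\begin{lemma}\label{lem:wind}
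Let $Y,Z\subset\C$, and let $\gamma$ be an affine automorphism of $\C$ such that $\gamma Y\cap Y$, $\gamma Z\cap Z$ and $\gamma Z\cap Y$ are empty.
Let $(u,v)$ be a loop based at $(u_0,v_0)$, made of a path in $Y\times Y$ followed by a path in $Z\times Z$. Then
\[
\wind(\gamma u-v)=\wind(u-\gamma^{-1}v_0)+\wind(v-\gamma u_0)\,.
\]
\end{lemma}
\begin{proof}
Call the two paths $(u',v')$ and $(u'',v'')$, and let $(u_1,v_1)$ be the point where the first one ends. We have homotopies
\begin{align*}
(u',v')&\simeq(u',v_0)(u_1,v')&&\textrm{in }Y\times Y,\\
(u'',v'')&\simeq(u'',v_1)(u_0,v'')&&\textrm{in }Z\times Z,\\
(u_1,v')(u'',v_1)&\simeq(u'',v_0)(u_0,v')&&\textrm{in }Z\times Y.
\end{align*}
So $(u,v)\simeq(u,v_0)(u_0,v)$ within a set on which $\gamma u-v$ does not vanish.
\end{proof}

\subsection{The extreme coefficient}

Choose lifts $F_\bullet$ and $\sN_\bullet$ of $F$ and $\sN$ to $\C$. The set
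\[
\Lambda_F:=\{\lambda\in\Lambda\ |\ F_\bullet\cap(\sN_\bullet+\lambda)\neq\emptyset\}
\]
is finite and non-empty. Order $\Lambda$ by declaring $a+b\tau>0$ if $b>0$, or if $b=0$ and $a>0$.
After translating $\sN_\bullet$ we may assume that $\max\Lambda_F=0$. We write $-r:=\min(\Lambda_F\cap\Z)$.

Let $\Phi$ and $\Psi$ be a fork and a noodle built on the images of $F_\bullet$ and $\sN_\bullet$ in $\tilde E$.
If $p\in\Phi\cap\Psi$, its $a$-th coordinate lifts to a unique point of $F_\bullet$, and this point lies on $\sN_\bullet+\lambda_a$ for a unique $\lambda_a\in\Lambda_F$.
We call $(\lambda_1,\dots,\lambda_4)$ the \textit{level} of $p$. The $a$-th coordinate of the comparison loop from $p^0$ to $p$ (see \S\ref{app:int}) has class
$\lambda_a(p)-\lambda_a(p^0)$ in $H_1(E)=\Lambda$.

The sum $I(\Psi,\Phi)$ is a Laurent polynomial in $h,s,t$ with matrix coefficients. We isolate part of it in three steps.

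\medskip

\noindent\textit{The exponent of $h$.} Up to a constant, it is the coefficient of $\tau$ in $\lambda_1+\dots+\lambda_4$.
As every $\lambda_a\leq0$, one power of $h$ collects exactly the points with level in $\Z^4$.

\medskip

\noindent\textit{The exponent of $s$.} Consider a comparison loop between two points with level in $\Z^4$. Its coordinates lift to loops $w_a$ in $\C^\times$.
Each runs first in the image $\hat F$ of $F_\bullet$, and then in the image $\hat\sN$ of $\sN_\bullet$. We claim that
\begin{equation}\label{eq:wind}
\wind(1-q^kw_a/w_b)=0\qquad\textrm{for all }k>0\textrm{ and all }a,b\,.
\end{equation}
Since $\max\Lambda_F=0$, Lemma \ref{lem:wind} applies with $Y=\hat F$, $Z=\hat\sN$, $\gamma=q^k$ and $(u,v)=(w_a,w_b)$.
Let $|w|=\varrho$ be the circle over $N$ that borders $\hat\sN$. The arc $\hat F$ meets this circle and misses the circle $|w|=|q|\varrho$. Therefore:
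\begin{itemize}
\item The loop $v$ lies outside the closed disc of radius $|q|\varrho$, which contains $q^ku_0$. So $\wind(v-q^ku_0)=\wind(v)$.
\item The connected set $q^{-k}\hat F$ contains $q^{-k}v_0$, misses $\hat F\cup\hat\sN$, and reaches larger moduli than $\hat F\cup\hat\sN$ does. So $\wind(u-q^{-k}v_0)=0$.
\end{itemize}
Hence $\wind(q^ku-v)=\wind(v)$, which is \eqref{eq:wind}.

By \eqref{eq:fg} and \eqref{eq:wind}, along these loops we may replace $g(x)$ by $x$, and $f(x)$ by $(1-x)^2/x$.
In particular the exponent of $s$ is $\lambda_1+\lambda_2-\lambda_3-\lambda_4$, up to a constant. As $-r\leq\lambda_a\leq0$,
one monomial in $h$ and $s$ collects exactly the points of level $(0,0,-r,-r)$.

\medskip

\noindent\textit{The exponent of $t$.} A comparison loop between two points of this level lifts to loops $\zeta_a$ in $\C$.
For $x=w_1/w_2$ and $\zeta=\zeta_1-\zeta_2$ we have
\[
\frac{(1-x)^2}{x}=-4\sin^2\pi\zeta=-4\pi^2\zeta^2\prod_{k\geq1}\Big(1-\frac{\zeta^2}{k^2}\Big)^2\,.
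\]
Apply Lemma \ref{lem:wind} with $Y=F_\bullet$, $Z=\sN_\bullet$, and $\gamma$ the translation by $k\geq1$.
The closures of the arcs $F_\bullet-j$, $j\geq1$, form a connected unbounded set that misses $Y\cup Z$.
So do the rectangles $\sN_\bullet+j$, $j\geq1$, together with the lifts of $O$ between them.
Both terms on the right in the lemma therefore vanish, and $\wind(k\pm\zeta)=0$. It follows that
\[
\wind f(w_1/w_2)=\wind\big((\zeta_1-\zeta_2)^2\big)\,.
\]
The same argument, with $Z=\sN_\bullet-r$ and the translation by $-k$, treats $f(w_3/w_4)$.

\medskip

We conclude that the coefficient of our monomial in $h$ and $s$ is, up to a unit, a tensor product $I_+\otimes I_-$.
Here $I_+$ is a planar twisted intersection, for the system $(\cU\boxtimes\cU)\otimes t^{[(b-a)^2]}$ with $\cU$ as in Example \ref{ex:uniform}(ii).
It pairs the product $N_i\times N_j$ of the long sides of $\sN_\bullet$ with one component of $F_\bullet\times F_\bullet$ minus the diagonal.
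The factor $I_-$ is defined in the same way from $\sN_\bullet-r$. By varying $\Phi$ and $\Psi$, we can choose the order of the sides
and the component freely and independently in the two factors. Proposition \ref{prop:key} is thus a consequence of the next lemma.

\begin{lemma}
For suitable choices, $I_+\neq0$ and $I_-\neq0$.
\end{lemma}
\begin{proof}
Let $R\subset\C$ be the horizontal ray that starts at the lift of $z_2$ just left of $\sN_\bullet$ and goes to the right.
It meets $F_\bullet$, and does so only along $\sN_\bullet$. Choose a large round disc $D$ that contains $F_\bullet$, $\sN_\bullet$ and the origin of $R$,
and has no lift of a marked point on its boundary. Let $L$ be the arc that bounds a thin neighborhood of $R\cap D$ in $D$, and let $L'$ be a parallel copy.

The ends of $F_\bullet$ lie outside this neighborhood. So an isotopy of $F_\bullet$ off $L$ would move it off $R$.
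This is impossible. Indeed $F$ and $N$ are in minimal position, so that crossing lifts of them to the universal cover of $E-\{z_1,\dots,z_n\}$ have linked endpoints.
Theorem \ref{thm:planar} now gives $\langle L,L'\rangle_{F_\bullet}\neq0$.

Each of $L$ and $L'$ meets $F_\bullet$ only along two strands that run parallel to $\sN_\bullet$. This splits $\langle L,L'\rangle_{F_\bullet}$ into four terms.
Each term equals $\langle N_1,N_2\rangle_{F_\bullet}$ or $\langle N_2,N_1\rangle_{F_\bullet}$, up to a sign, a power of $t$ and parallel transport.
So one of these two pairings is non-zero, and then so is the contribution to it of one of the two components. This settles $I_+$.
For $I_-$, use the ray that starts just right of $\sN_\bullet-r$ and goes to the left.
\end{proof}

\subsection{End of the proof of the Main Theorem}

\begin{theorem}\label{thm:faithful}
The representation $\mu_n$ is faithful for every $n\geq3$.
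\end{theorem}
\begin{proof}
Let $\beta\in\ker\mu_n$, and let $F_0$ be a $z_1$-meridian disjoint from $N$. The monodromy of $\beta$ sends the classes of the forks over $F_0$,
with all their flat sections, onto the classes of the forks over $\beta F_0$. The former vanish on all noodles, and hence so do the latter.
These classes are unchanged by isotopy. By Proposition \ref{prop:key}, $\beta F_0$ can be isotoped off $N$.

The kernel is normal, and $\PH_{1,n}$ acts transitively on isotopy classes of $z_2$-meridians. So for every $z_1$-meridian $F_0$,
the curve $\beta F_0$ can be isotoped off each $z_2$-meridian that is disjoint from $F_0$.

The rest uses only standard facts from \cite{FM}. The complement of a thin annulus $W$ around $F_0$ is an annulus with $n-1\geq2$ marked points.
It is filled by two $z_2$-meridians: take any one, and its image under a high power of a pure pseudo-Anosov map.
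Passing to geodesic representatives, $\beta F_0$ misses both. It therefore lies in the complementary region that contains $z_1$.
This region is an annulus isotopic to $W$ with no other marked point, so $\beta F_0$ is isotopic to $F_0$.

Thus $\beta$ fixes every $z_1$-meridian up to isotopy. Two of them fill $E-\{z_1,\dots,z_n\}$, because $\PH_{1,n}$ contains pseudo-Anosov point-pushing maps.
Hence $\beta$ has finite order. As $\PH_{1,n}$ is torsion-free, $\beta=1$.
\end{proof}

Since $\PH_{1,n}$ is finitely generated, $\mu_n$ is defined over a finitely generated subfield of $\kk$, which embeds in $\C$.
Inducing to $\HB_{1,n}$ proves the Main Theorem for $n\geq3$. For $n\leq2$ the whole group $\Mod_{1,n}$ is linear \cite{Sor}. \qed

\subsection{Variations}

\begin{corollary}
Let $G$ be a subgroup of the mapping class group of a compact oriented surface of genus one, with any number of marked points and boundary components.
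If the image of $G$ in $\SL_2(\Z)$ contains no hyperbolic element, then $G$ is linear.
\end{corollary}
\begin{proof}
Gluing a disc with two marked points to each boundary component gives an embedding in some $\Mod_{1,n}$ \cite[Theorem 3.18]{FM}.
If the image of $G$ is finite, a finite index subgroup of $G$ lies in $\HB_{1,n}$. Otherwise the image contains a unipotent element $u\neq1$.
If a conjugate $u'$ of $u$ in the image had a different fixed line, then $uu'^k$ would be hyperbolic for large $k$.
So $G$ preserves a rational line, and is conjugate to a subgroup of $\HB_{1,n}$.
\end{proof}

The corollary covers the stabilizers of non-separating curves, and the groups of mapping classes that extend over a trivial tangle in a solid torus.
It also covers the kernel of $\PH_{1,n}\to\SL_2(\Z)$, whose product with $\Z^2$ is the pure braid group of the torus.

\begin{remark}\label{rem:full}
The local system $\cK$ is what stops us from treating all of $\Mod_{1,n}$. A character of $H_1(E)$ that is invariant under a hyperbolic matrix has finite order,
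so it cannot single out the extreme levels. The unit $g$ does not help here: \eqref{eq:wind} holds only after one direction has been made extreme.
We do not know whether $\Mod_{1,n}$ is linear for $n\geq4$.
\end{remark}


\appendix

\section{Conventions}

\subsection{Paths and local systems}\label{app:ls}

Paths are composed from left to right, and mapping classes from right to left. We write $\wind(u)$ for the winding number about $0$ of a loop $u$ in $\C^\times$.
Let $\varphi$ be a nowhere vanishing function and $\lambda$ an invertible scalar. We denote by $\lambda^{[\varphi]}$ the rank one local system whose monodromy along a loop $\alpha$ is
$\lambda^{\wind(\varphi\circ\alpha)}$. A continuous branch $\theta$ of $\frac1{2\pi}\arg\varphi$ defines a flat section $[\theta]$, and $[\theta+1]=\lambda[\theta]$.

\subsection{Twisted intersections}\label{app:int}

Let $X$ be an oriented manifold of dimension $2d$, with a subspace $X'$ and a local system $\cL$.
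Let $\Phi\subset X-X'$ be an oriented open $d$-cell that is a closed submanifold of $X$.
A flat section $\xi$ of $\cL$ over $\Phi$ defines a Thom class $[\Phi,\xi]\in H^d(X,X';\cL)$.

Let $\Psi$ be a $d$-cube in $X$, transverse to $\Phi$ and with boundary in $X'$. For $p\in\Psi\cap\Phi$, let $\epsilon_p$ be the intersection sign.
Let $\iota_p$ send a flat section over $\Phi$ to the flat section over $\Psi$ that has the same value at $p$. The \textit{twisted intersection} is
\[
I(\Psi,\Phi):=\sum_{p\in\Psi\cap\Phi}\epsilon_p\,\iota_p\,.
\]
If $\eta$ is a flat section of the dual of $\cL$ over $\Psi$, the value of $[\Phi,\xi]$ on the relative cycle $(\Psi,\eta)$ is $\eta\big(I(\Psi,\Phi)\xi\big)$.

The \textit{comparison loop} from $p^0$ to $p$ goes from $p^0$ to $p$ in $\Phi$ and returns in $\Psi$. The monodromy of $\cL$ along it is $\iota_{p^0}^{-1}\iota_p$.


\end{document}
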